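\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mod}{\mathrm{Mod}_{AT}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\E}{\mathcal{E}}

\title[Fixed points in asymptotic Teichm\"uller spaces]{Fixed points of bounded groups in asymptotic Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperbolic Riemann surface. Fujikawa and Matsuzaki proved that a finite subgroup of the asymptotic Teichm\"uller modular group fixes a point of the asymptotic Teichm\"uller space $AT(X)$, provided that $X$ has bounded geometry. We prove that, for every $X$, a countable subgroup fixes a point if and only if its orbits are bounded. This solves the asymptotic Nielsen realization problem for all surfaces. It also shows that a countable group of quasisymmetric circle maps with uniformly bounded distortion at small scales is conjugate to a group of symmetric maps. Finally, we show that the theorem fails for uncountable groups.
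\end{abstract}

\maketitle

\section{Introduction}

Let $X=\HH/\Gamma$ be a hyperbolic Riemann surface, with no restriction on its topology or geometry. Homotopies are taken relative to the ideal boundary. A quasiconformal map is {\it asymptotically conformal} if its Beltrami coefficient is arbitrarily small outside large compact sets. The {\it asymptotic Teichm\"uller space} $AT(X)$ is the set of quasiconformal maps $f:X\to Y$, where $f_1$ and $f_2$ are identified when $f_2\circ f_1^{-1}$ is homotopic to an asymptotically conformal map. It was introduced by Gardiner and Sullivan \cite{GS} for the disk and by Earle, Gardiner and Lakic \cite{EGL} in general. It carries the quotient of the Teichm\"uller metric.

A quasiconformal map $h:X\to X$ acts isometrically on $AT(X)$ by $[f]\mapsto[f\circ h^{-1}]$. These isometries form the {\it asymptotic Teichm\"uller modular group} $\Mod(X)$. A subgroup $H$ has bounded orbits exactly when there is $K$ such that each element of $H$ is induced by a map that is $K$-quasiconformal outside a compact set. The compact set may depend on the element.

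Kerckhoff \cite{Ke} solved the Nielsen realization problem by showing that a finite group of mapping classes of a closed surface fixes a point of the Teichm\"uller space. Markovic \cite{Ma} proved that every uniformly quasisymmetric group of circle maps is quasisymmetrically conjugate to a M\"obius group. Consequently, for any $X$, a group of mapping classes with bounded orbits in the Teichm\"uller space $T(X)$ has a fixed point there.

Fujikawa and Matsuzaki found a fixed point in $AT(X)$ for finite cyclic subgroups of $\Mod(X)$ in \cite{FM1}, and for all finite subgroups in \cite{FM2}. Both theorems assume that $X$ has {\it bounded geometry}. Roughly, this means that $X$ has no ideal boundary and that its injectivity radius is pinched between two positive constants away from the cusps. Two problems remained open (cf. \cite{FM2}): to remove this assumption, and to decide whether bounded orbits suffice, as they do in $T(X)$. We settle both.

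\begin{theorem}\label{thm:main}
Let $X$ be any hyperbolic Riemann surface. A countable subgroup of $\Mod(X)$ fixes a point of $AT(X)$ if and only if it has bounded orbits.
\end{theorem}

For a circle homeomorphism $h$, let $M(h)$ be the upper limit of $|h(I)|/|h(J)|$ over adjacent arcs $I,J$ of equal length tending to zero. The map $h$ is {\it symmetric} if $M(h)=1$.

\begin{corollary}\label{cor}
{\rm (a)} For every hyperbolic Riemann surface $X$, every finite subgroup of $\Mod(X)$ fixes a point of $AT(X)$.

{\rm (b)} A countable group $H$ of quasisymmetric circle maps is quasisymmetrically conjugate to a group of symmetric maps if and only if $\sup_{h\in H}M(h)<\infty$.
\end{corollary}

The cardinality assumption cannot be dropped.

\begin{theorem}\label{thm:example}
There are a surface $X$ with an upper bounded geodesic pants decomposition and an abelian subgroup of $\Mod(X)$ that has bounded orbits and fixes no point of $AT(X)$.
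\end{theorem}

Our method comes from \v Sari\'c's description of asymptotically conformal maps in Fenchel-Nielsen coordinates \cite{Sa}. He recenters the lifts of a map along pants curves that leave every compact set, and studies the limits. He then observes that twists in a common direction change a cross-ratio by a definite amount, so that they cannot disappear in the limit. We recenter along arbitrary sequences, and we apply the second observation to earthquakes. The outcome is a canonical way to put a M\"obius structure on the circle, which commutes with such limits.

To state it, let $G=PSL_2(\R)$, with a left invariant Riemannian metric $d$ and Haar measure $dx$, and let $S^1=\R\cup\{\infty\}$. A map of $S^1$ is {\it $K$-quasisymmetric} if it has a $K$-quasiconformal extension to $\HH$, and {\it normalized} if it fixes $0,1,\infty$. For quasisymmetric $u$ and $x\in G$, let $u\cdot x\in G$ be the element that agrees with $u\circ x$ at $0,1,\infty$. This defines an action on $G$ by quasi-isometric homeomorphisms. The {\it recentered map}
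$$
u_x=(u\cdot x)^{-1}\circ u\circ x
$$
is normalized, and $(u\circ v)_x=u_{v\cdot x}\circ v_x$.

A {\it network} is a pair $N=(k,\mu)$ of a symmetric uniformly continuous function $k:G\times G\to[0,1]$ and a Radon measure $\mu$ on $G$ such that, for some $M$,
\begin{gather}
k(x,y)=1\ \text{ if } d(x,y)\le 3,\qquad k(x,y)=0\ \text{ if } d(x,y)\ge M,\nonumber\\
\mu(\overline B(x,1))\ge 1/M,\qquad \mu(B(x,1))\le M\qquad(x\in G).\label{eq:balls}
\end{gather}
A family of networks is {\it bounded} if one constant $M$ and one modulus of continuity serve for all its members. We use locally uniform convergence for $k$ and weak* convergence for $\mu$, so a bounded family has compact bounded closure. The pull-back of $N$ by a homeomorphism $w$ of $G$ is denoted by $w^*N$.

\begin{proposition}\label{prop}
One can assign to each network $N$ a normalized quasisymmetric map $u_N$ with the following properties.

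{\rm (i)} If $N,N'$ are networks, $w$ is quasisymmetric and $w^*N'=N$, then $u_{N'}\circ w\circ u_N^{-1}\in G$.

{\rm (ii)} On a bounded family, the maps $u_N$ are uniformly quasisymmetric and depend continuously on $N$.
\end{proposition}

\begin{remark}
The map $u_N$ is a critical point of the length of a geodesic current. For closed surfaces this is Kerckhoff's idea \cite{Ke}, extended to currents by Hensel and Sapir \cite{HS}. In our setting the length is infinite, and the main task is to prove uniqueness and uniform bounds without it. We use neither Markovic's theorem nor the convergence group theorem. The former follows from our arguments (cf. Remark \ref{rem:Markovic}).
\end{remark}

\section{The fixed points of countable groups}

In this section we assume Proposition \ref{prop}. Its proof, in Sections \ref{sec:balanced} and \ref{sec:network}, is independent of the present section.

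Call a quasisymmetric map $u$ {\it compatible} if $u\Gamma u^{-1}\subset G$. Compatible maps represent the points of $T(X)$, by \cite{DE}. A sequence in $G$ {\it diverges} if it leaves every compact subset of $\Gamma\backslash G$. We repeatedly use the compactness of the set of normalized $K$-quasisymmetric maps. The first half of the next lemma is the recentering argument of \cite{Sa}. For the second half compare \cite{EMS}.

\begin{lemma}\label{lem:criterion}
Compatible maps $u,v$ define the same point of $AT(X)$ if and only if $\lim u_{x_i}=\lim v_{x_i}$ for every divergent sequence $x_i$ along which both limits exist.
\end{lemma}

\begin{proof}
The map $x\mapsto v\cdot x$ induces a homeomorphism $\Gamma\backslash G\to v\Gamma v^{-1}\backslash G$, so we may assume that $v=\id$. Suppose that $u$ extends to a lift of an asymptotically conformal map. The recentered extensions have Beltrami coefficients tending to zero on compact subsets of $\HH$. Their limits are conformal and normalized, so $u_{x_i}\to\id$.

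Conversely, the Douady-Earle extension \cite{DE} is conformally natural, and its Beltrami coefficient at a given point depends continuously on the boundary map. If $u_{x_i}\to\id$ along all divergent sequences, then this extension descends to an asymptotically conformal map.
\end{proof}

Put $d_u(x,y)=d(u\cdot x,u\cdot y)$, and note that $x^*d_u=d_{u_x}$. Fix $K$. By Mori's H\"older estimate, there are $C_0\geq 1$ and $\theta\in(0,1]$ such that $d_u\le C_0\max(d,d^\theta)$ for all $K$-quasisymmetric $u$. Let $\mathcal D$ be the set of metrics $D$ on $G$ with
$$
d\le D\le C_0\max(d,d^\theta).
$$
It is $G$-invariant, and compact for locally uniform convergence. We attach almost canonical measures to these metrics. The proof combines the classical construction of Haar measure \cite{We} with a normalization carried out scale by scale.

\begin{lemma}\label{lem:Haar}
There are continuous $G$-equivariant maps $D\mapsto\mu_m^D$, $m\geq 1$, from $\mathcal D$ to Radon measures on $G$ that satisfy \eqref{eq:balls} with a single constant $M$. They can be chosen so that, for each $f\in C_c(G)$,
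$$
\mu_m^D(f\circ w)-\mu_m^{D'}(f)\to0\qquad(m\to\infty)
$$
uniformly over all $D,D'\in\mathcal D$ and all bijective isometries $w:(G,D)\to(G,D')$ with $w(1)=1$.
\end{lemma}

\begin{proof}
Let $\phi_x^r=\min\{1,(2-D(x,\cdot)/r)^+\}$. There is $q$ such that, for $r\le1/2$ and $D\in\mathcal D$, every $D$-ball of radius $1$ is covered by at most $r^{-q}$ $D$-balls of radius $r$. Put $q'=2q+2$. Choose $r_0\le 1/4$ so that
$$
r(q'\log(1/r)+4)\le\sqrt r\quad\text{and}\quad e^2r\le1\qquad\text{for } r\le r_0^2.
$$
Say that a monotone sublinear functional $p$ on $C_c^+(G)$ is {\it regular at scale $r$} if $e^{-2}\le p(\phi_x^r)\le r^{-q'}$ for all $x$.

Suppose that $p$ is regular at a scale $r\le r_0^2$. Define
$$
F(x)=\log p(\phi_x^r),\qquad V(y)=\max_z\big(F(z)-D(y,z)/r\big),\qquad p'(f)=p(e^{-V}f).
$$
We claim that $p'$ is regular at scale $\sqrt r$. We have $V\ge F(x)-2$ on the support of $\phi_x^r$. Thus $p'(\phi_x^r)\le e^2$, and $p'(\phi_y^{\sqrt r})\le e^2r^{-q}\le(\sqrt r)^{-q'}$. If $z$ realizes the maximum for $y$, then $V(z)=F(z)$ and $D(y,z)\le r(q'\log(1/r)+2)$. So $V\le F(z)+2$ on the support of $\phi_z^r$, and $\phi_z^r\le\phi_y^{\sqrt r}$. This gives $p'(\phi_y^{\sqrt r})\ge e^{-2}$ and proves the claim.

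Given $n$, start at the scale $r=r_0^{2^n}$ with
$$
p(f)=\inf\Big\{\sum c_i:\ f\le\sum c_i\phi^r_{x_i},\ c_i\ge0\Big\},
$$
where the sums are finite. Here $p(\phi_x^r)=1$. After $n$ steps we obtain a functional $p_n^D$ that is regular at scale $r_0$. It is defined from $D$ alone, so isometries carry $p_n^D$ to $p_n^{D'}$. Each step involves only points at bounded distance and is continuous in $D$. Hence $p_n^D(f)$ is continuous in $(D,f)$ for $f$ supported in a fixed ball. By regularity, it is Lipschitz in such $f$ for the supremum norm, uniformly in $n$ and $D$.

Every pointwise limit of functionals $p_n^{D_n}$, as $n\to\infty$, is additive. Indeed, $p_n^D$ is given by the same infimum as $p$, with all the $\phi_x^r$ multiplied by one positive function. Given $f_1,f_2$ and $\epsilon>0$, take $g\in C_c^+(G)$ equal to $1$ on their supports, and put $f=f_1+f_2+\epsilon g$. For large $n$, the functions $f_1/f$ and $f_2/f$, extended by zero, vary by less than $\epsilon$ on the support of each $\phi_x^r$. A covering sum for $f$ then splits into covering sums for $f_1$ and $f_2$, which gives
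$$
p_n^D(f_1)+p_n^D(f_2)\le(1+2\epsilon)\big(p_n^D(f_1+f_2)+\epsilon p_n^D(g)\big).
$$
So every such limit is a Radon measure.

Now fix $m$. Take a continuous $\chi\ge0$ of integral $1$ supported in $B(1,\frac1{2m})$. Put $\chi_x(y)=\chi(x^{-1}y)$ and $f^\chi=\int f(x)\chi_x\,dx$, and define $\mu_m^D=p_n^D(\chi_x)\,dx$. If $n=n(m)$ is large enough, then
\begin{equation}\label{eq:almost}
p_n^D(f^\chi)\le\mu_m^D(f)\le p_n^D(f^\chi)+1/m
\end{equation}
for all $D$ and all Borel functions $0\le f\le1$ supported in $B(1,m+1)$. The first inequality is sublinearity. The second holds because the two expressions agree for a measure, and the functions $\chi_x$ and $f^\chi$ involved form relatively compact families.

The bounds \eqref{eq:balls} follow from \eqref{eq:almost}, regularity and equivariance. For fixed $f\geq 0$, the functions $f\circ w$ are equicontinuous and have uniformly bounded supports. So the last assertion follows from \eqref{eq:almost} and $p_n^D(f\circ w)=p_n^{D'}(f)$.
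\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
A group of isometries with a fixed point has bounded orbits. For the converse, replace the given group by a countable group $H$ of quasiconformal mapping classes that maps onto it. We also write $h$ for the boundary map of a lift of $h\in H$. Then $H$ acts by pull-back on $\Gamma$-invariant objects on $G$. Choose a symmetric subadditive length function $|h|$ on $H$ with finite sublevel sets.

There is $K$ such that every $h\in H$ has a representative that is $K$-quasiconformal outside a compact set. Setting its Beltrami coefficient equal to zero on that set gives a compatible $K$-quasisymmetric map $v_h$ that defines the same point of $AT(X)$ as $h$. We take $v_1=\id$. The metrics
$$
D_j=\sup_{h\in H}e^{-|h|/j}d_{v_h}\qquad(j\geq 1)
$$
are $\Gamma$-invariant and belong to $\mathcal D$.

Fix $g\in H$ and $j$. The maps $v_h\circ g$ and $v_{hg}$ define the same point of $AT(X)$. By Lemma \ref{lem:criterion}, $x_i^*g^*d_{v_h}$ and $x_i^*d_{v_{hg}}$ have the same limits along any divergent sequence $x_i$. On a compact set and up to any given error, only finitely many $h$ contribute to the suprema defining $x_i^*g^*D_j$ and $x_i^*D_j$. Therefore
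\begin{equation}\label{eq:metric}
e^{-|g|/j}\lim_i x_i^*D_j\le\lim_i x_i^*g^*D_j\le e^{|g|/j}\lim_i x_i^*D_j
\end{equation}
whenever these limits exist.

We turn the metrics into networks. Fix a Lipschitz function $\kappa:[0,\infty)\to[0,1]$ with compact support that equals $1$ on $[0,3C_0]$. The pairs $N_{m,j}=(\kappa\circ D_j,\mu_m^{D_j})$ form a bounded family of $\Gamma$-invariant networks. Metrize the convergence of pairs $(k,\mu)$ by a distance $\rho$ of the form $\sum_l2^{-l}\min(1,s_l)$, where the $s_l$ are seminorms. For a $\Gamma$-invariant network $N$, put
$$
e_g(N)=\limsup_{x\to\infty}\rho(x^*g^*N,x^*N),
$$
where $x\to\infty$ in $\Gamma\backslash G$. We claim that
\begin{equation}\label{eq:defect}
\limsup_{j\to\infty}e_g(N_{m,j})\le\epsilon_m,
\end{equation}
where $\epsilon_m\to0$ and $\epsilon_m$ does not depend on $g$.

To see this, choose $x_j$ realizing $e_g(N_{m,j})$ up to $1/j$. By \eqref{eq:metric}, we can take $x_j$ so far out that $x_j^*g^*D_j-x_j^*D_j\to0$ locally uniformly. After passing to a subsequence, $x_j^*D_j\to D$, $(g\cdot x_j)^*D_j\to D'$ and $g_{x_j}\to w$. Since $x^*g^*=(g_x)^*(g\cdot x)^*$, the map $w$ is an isometry from $(G,D)$ to $(G,D')$, and it fixes $1$. The two pairs being compared converge to $(\kappa\circ D,w^*\mu_m^{D'})$ and $(\kappa\circ D,\mu_m^D)$. So \eqref{eq:defect} follows from Lemma \ref{lem:Haar}.

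Hence we can choose $N_m=(k_m,\mu_m)$ among the $N_{m,j}$ so that $e_g(N_m)\to0$ for every $g$. We glue these networks slowly. Let $r(x)$ be the distance from $x$ to a base point in $\Gamma\backslash G$. Choose $R_1\ge10$ and $R_{m+1}\ge10mR_m$ such that, for $m\ge2$,
\begin{equation}\label{eq:far}
\rho(x^*g^*N_m,x^*N_m)\le e_g(N_m)+1/m\quad\text{if } |g|\le m,\ r(x)\ge R_{m-1}.
\end{equation}
Let $t(x)$ equal $1$ for $r(x)\le R_1$, equal $m$ for $r(x)=R_m$, and be linear in $\log r(x)$ in between. Put $\lambda_m=(1-|t-m|)^+$ and
$$
\mu=\sum_m\lambda_m\mu_m,\qquad k(x,y)=\sum_m\frac{\lambda_m(x)+\lambda_m(y)}2\,k_m(x,y).
$$
The Lipschitz constant of $t$ is less than $1/10$, so $N=(k,\mu)$ is a $\Gamma$-invariant network.

Let $x_i$ diverge and let $g\in H$. Since $g$ induces a quasi-isometry of $\Gamma\backslash G$, both $t(x_iy)-t(x_i)$ and $t(g\cdot(x_iy))-t(x_i)$ tend to zero locally uniformly in $y$. Thus $x_i^*N$ and $x_i^*g^*N$ are asymptotic to
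$$
\sum_m\lambda_m(x_i)\,x_i^*N_m\qquad\text{and}\qquad\sum_m\lambda_m(x_i)\,x_i^*g^*N_m,
$$
respectively. By \eqref{eq:far}, they have the same limits.

Put $u=u_N$. By Proposition \ref{prop}(i), $u$ is compatible and $u_x=u_{x^*N}$ for all $x\in G$. Pass to a subsequence along which $x_i^*N\to N'$, $(g\cdot x_i)^*N\to N''$ and $g_{x_i}\to w$. We have just shown that $w^*N''=N'$. Both parts of Proposition \ref{prop} now give
$$
(u\circ g)_{x_i}=u_{g\cdot x_i}\circ g_{x_i}\to u_{N''}\circ w=u_{N'}=\lim u_{x_i}.
$$
By Lemma \ref{lem:criterion}, $u\circ g$ and $u$ define the same point of $AT(X)$. This point is fixed by $H$. {\it End of proof of Theorem \ref{thm:main}.}

\medskip

\noindent{\it Proof of Corollary \ref{cor}.}
Part (a) is immediate. For (b), take $X$ to be the disk. The number $M(h)$ and the least dilatation near the circle of an extension of $h$ bound each other. Moreover, the symmetric maps are the boundary values of asymptotically conformal maps \cite{GS}. So $\sup_H M(h)<\infty$ means that $H$ has bounded orbits, and $H$ fixes $[u]$ exactly when $uHu^{-1}$ consists of symmetric maps. {\it End of proof of Corollary \ref{cor}.}

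\begin{remark}\label{rem:Markovic}
Let $H$ be a group of $K$-quasisymmetric maps, of any cardinality. The metric $D=\sup_hd_h\in\mathcal D$ is $H$-invariant, and so is any limit $\mu$ of the functionals $p_n^D$. Proposition \ref{prop}(i), applied to $(\kappa\circ D,\mu)$, conjugates $H$ into $G$. This recovers the theorem of \cite{Ma}.
\end{remark}

\section{The failure for uncountable groups}

We use the following part of \cite[Theorem 1]{Sa}. If $Y$ has an upper bounded geodesic pants decomposition $\{\alpha_n\}$ and $f:Y\to Y'$ is asymptotically conformal, then $l_{f(\alpha_n)}(Y')/l_{\alpha_n}(Y)\to1$.

\medskip

\noindent{\it Proof of Theorem \ref{thm:example}.}
Fix a compact bordered Riemann surface $S$ of genus one with one boundary curve. Glue copies $P_1,P_2,\dots$ of a compact bordered pair of pants into a periodic chain, and close the initial boundary curve with a copy of $S$. Join the free boundary curve of $P_n$ to a copy $S_n$ of $S$ by a flat cylinder of modulus $n$. Call the result $X$.

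Infinitely many disjoint annuli of equal modulus separate any compact set from the end of $X$, so $X$ has no ideal boundary. Choose a curve of one fixed slope in every copy of $S$, and add the obvious separating curves. All these curves have annular neighborhoods of modulus bounded below. They therefore give an upper bounded pants decomposition on every $Y\in T(X)$.

Let $a$ and $b$ be diffeomorphisms of $S$, equal to the identity near the boundary, that induce elements of $SL_2(\mathbb Z)$ of orders $4$ and $6$. We choose them so that $a$ exchanges the slopes $1,-1$ and $b$ permutes the slopes $0,1,\infty$ cyclically. Then $a^{12}$ and $b^{12}$ are isotopic to powers of the boundary Dehn twist.

Let $\mathcal F$ be a family of $2^{\aleph_0}$ infinite subsets of $\mathbb N$ with pairwise finite intersections. Color each $A\in\mathcal F$ by $a$ or $b$. Let $h_A$ act by this color on each $S_n$ with $n\in A$, and by the identity elsewhere. Let $H\subset\Mod(X)$ be the group generated by the $h_A$.

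Compactly supported mapping classes act trivially on $AT(X)$, so $H$ is abelian. The class $h_A^{12}$ twists a fixed number of times in cylinders whose moduli tend to infinity on every $Y\in T(X)$, so it also acts trivially. Hence each element of $H$ is induced by a map that is the identity outside the $S_n$ and equals some $a^i$ or $b^i$, $0\le i<12$, on each $S_n$. Thus $H$ has bounded orbits.

Suppose that $H$ fixes the class of $Y\in T(X)$. Let $l_n(s)$ be the length on $Y$ of the curve of slope $s$ in $S_n$. For $s=0,\pm1,\infty$ these lengths are bounded above, and they are bounded away from zero by the collar lemma. Put
$$
\sigma_n=|l_n(1)-l_n(-1)|,\qquad\tau_n=|l_n(0)-l_n(1)|+|l_n(\infty)-l_n(1)|.
$$
The trace identity
$$
2\cosh\frac{l_n(0)}2\cosh\frac{l_n(\infty)}2=\cosh\frac{l_n(1)}2+\cosh\frac{l_n(-1)}2
$$
has no solution with four equal positive lengths. So $\sigma_n+\tau_n\ge c$ for some $c>0$.

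Each $h_A$ is homotopic to an asymptotically conformal self-map of $Y$. By the result quoted above, $\sigma_n\to0$ along $A$ if $A$ has color $a$, and $\tau_n\to0$ along $A$ if $A$ has color $b$. Let $E=\{n:\sigma_n<c/2\}$. Then $A\setminus E$ is finite in the first case, and $A\cap E$ is finite in the second. Thus $E$ determines the coloring. There are more colorings of $\mathcal F$ than subsets of $\mathbb N$, so for some coloring there is no fixed point. {\it End of proof of Theorem \ref{thm:example}.}

\section{The balanced geodesic currents}\label{sec:balanced}

A {\it current} is a Radon measure $\alpha$ on the space of unoriented geodesics of $\HH$ (cf. \cite{Bo}). Homeomorphisms of $S^1$ act on currents. Let $\|\alpha\|$ be the supremum of the masses of the sets of geodesics meeting an open unit disk. Call $\alpha$ {\it uniform} if its $G$-orbit has compact closure and every current in this closure has full support. A uniform current has finite norm. By compactness of the normalized $K$-quasisymmetric maps, a quasisymmetric image of a uniform current is uniform.

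Realize $\HH$ in the Minkowski space $\R^{2,1}$ and fix $o\in\HH$. Let $n_\gamma$ be a unit normal to the geodesic $\gamma$ with $\langle n_\gamma,o\rangle\le0$. For $\|\alpha\|<\infty$ and a future null vector $\xi$, put
$$
V_\alpha(\xi)=\int\langle n_\gamma,\xi\rangle^+\,d\alpha(\gamma).
$$
The integrand vanishes unless $\gamma$ meets the ray from $o$ to $\xi$. If it meets the ray at distance $t$ from $o$, then the integrand is at most $e^{-t}|\langle o,\xi\rangle|$. So the integral converges and is continuous in $\xi$. When $\alpha$ is a measured lamination, $V_\alpha$ is the infinitesimal earthquake along $\alpha$ (cf. \cite{Ga}).

We call $\alpha$ {\it balanced} if $V_\alpha$ is the restriction of a linear function. Equivalently,
\begin{equation}\label{eq:balanced}
\int\sum_ic_i\langle n_\gamma,\xi_i\rangle^+\,d\alpha(\gamma)=0\qquad\text{whenever}\quad\sum_ic_i\xi_i=0,
\end{equation}
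for finite sums of future null vectors. The integrand in \eqref{eq:balanced} equals $\frac12\sum c_i|\langle n_\gamma,\xi_i\rangle|$. It is therefore continuous in $\gamma$ and independent of $o$ and of the signs of the normals. It follows that the condition is $G$-invariant. By the exponential decay above, it also passes to weak* limits of currents with bounded norms.

\begin{lemma}\label{lem:unique}
Let $\alpha$ be uniform and let $u$ be quasisymmetric. If $\alpha$ and $u_*\alpha$ are both balanced, then $u\in G$.
\end{lemma}

\begin{proof}
We first rewrite \eqref{eq:balanced} in the upper half-plane. Identify $\R^{2,1}$ with the real polynomials of degree at most two, equipped with the discriminant. The geodesic $\gamma=(a,b)$, where $-\infty<a<b\le\infty$, has the unit normal
$$
q_\gamma(t)=\frac{(t-a)(b-t)}{b-a}.
$$
Formulas at $b=\infty$ are understood as limits. Evaluation at $t\in\R$ and the leading coefficient give null vectors $\xi_t$ and $\xi_\infty$ in the same half-cone. The vector $(\xi_r-\xi_0)/r-r\xi_\infty$ does not depend on $r>0$, and $q_\gamma$ has nonpositive leading coefficient. So \eqref{eq:balanced} gives $\int(\varphi_s-\varphi_r)\,d\alpha=0$ for $0<s<r$, where
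$$
\varphi_r(\gamma)=\frac{q_\gamma(r)^+-q_\gamma(0)^+}{r}=R(\gamma/r)+c(\gamma)\,1_{\{a<0,\ r<b\}},\qquad c(\gamma)=\frac{b+a}{b-a},
$$
and
$$
R(a,b)=\begin{cases}(1-a)(b-1)/(b-a)&\text{if }0\le a<1<b,\\ -1/(b-a)&\text{if }a<0,\ 1<b,\\ ab/(b-a)&\text{if }a<0<b\le1,\\ 0&\text{otherwise.}\end{cases}
$$

The function $R$ is uniformly continuous on each of the first three regions, for the chordal metric. It is bounded by a constant times the chordal distance between $a$ and $b$. The geodesics in these regions for which this distance is comparable to $2^{-n}$ lie near $0$, $1$ or $\infty$, and have mass $O(\|\alpha\|)$. Hence
$$
B_\alpha(r)=\int R(\gamma/r)\,d\alpha(\gamma)
$$
is $O(\|\alpha\|)$. Moreover, the geodesics for which $\gamma/r$ has chordal size at most $\epsilon$ contribute $O(\epsilon\|\alpha\|)$. We obtain
\begin{equation}\label{eq:flux}
\int_{\{a<0,\ s<b\le r\}}c\,d\alpha=B_\alpha(r)-B_\alpha(s).
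\end{equation}

By Thurston's theorem \cite{Th}, $u$ is the boundary map of a left earthquake. After composing on both sides with elements of $G$, and changing $\alpha$ accordingly, we may assume that this earthquake is the identity on a stratum whose closure contains the geodesic $(0,\infty)$. All other strata then move in the same direction. Thus $u$ fixes $0$ and $\infty$, and $u(t)\ge t$ for all real $t$. Consequently
$$
\delta(\gamma):=c(u\gamma)-c(\gamma)\ge0\qquad\text{if }a<0<b<\infty.
$$
Apply \eqref{eq:flux} to $u_*\alpha$ at $u(s),u(r)$, and subtract \eqref{eq:flux} for $\alpha$. The result is
\begin{equation}\label{eq:difference}
\int_{\{a<0,\ s<b\le r\}}\delta\,d\alpha=J(r)-J(s),\qquad J(r)=\int\big(R(u_r\gamma)-R(\gamma)\big)\,d\alpha_r.
\end{equation}
Here $u_r(t)=u(rt)/u(r)$, and $\alpha_r$ is the image of $\alpha$ under $t\mapsto t/r$. The function $J$ is bounded, so $\delta$ is integrable over $\{a<0<b<\infty\}$.

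Now recenter. Let $r_i$ tend to $0$ or to $\infty$, and assume that $u_{r_i}\to w$ and $\alpha_{r_i}\to\alpha'$. For a compact set $E\subset\{a<0<b<\infty\}$, the integral of $\delta$ over $r_iE$ tends to zero. Since $c$ is scale invariant and $\alpha'$ has full support, $c(w\gamma)=c(\gamma)$ whenever $a<0<b<\infty$. This says that $w(a)/a=w(b)/b$, so $w=\id$.

Therefore $u_r\to\id$ uniformly on $S^1$ as $r\to0$ and as $r\to\infty$. The maps $u_r$ preserve each region in the definition of $R$, and the norms of $\alpha_r$ and $(u_r)_*\alpha_r$ are bounded. The properties of $R$ listed above give $J(r)\to0$ at both ends. By \eqref{eq:difference}, $\delta$ vanishes $\alpha$-almost everywhere, and hence everywhere. Thus $u$ is linear.
\end{proof}

\begin{lemma}\label{lem:bound}
Let $\mathcal K$ be a compact $G$-invariant set of currents of full support. There is $K'$ such that every quasisymmetric $u$ for which $u_*\alpha$ is balanced for some $\alpha\in\mathcal K$ is $K'$-quasisymmetric.
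\end{lemma}

\begin{proof}
Four points of $S^1$ cut it into four open arcs. The geodesics joining two opposite arcs form a {\it box} $B$, and the other two arcs give the opposite box $B^\perp$. Call the $G$-images of $(-\infty,0)\times(1,2)$ {\it squares}. The opposite of a square is a square. By compactness, the masses that members of $\mathcal K$ give to squares lie between two positive constants $c$ and $C$. One of $B,B^\perp$ is always contained in a square. So, for $\alpha\in\mathcal K$, any quasisymmetric $u$ and any box $B$,
\begin{equation}\label{eq:boxes}
\min\{u_*\alpha(B),u_*\alpha(B^\perp)\}\le C.
\end{equation}

We claim that the balanced currents $\beta=u_*\alpha$ have bounded norms. Suppose instead that $\|\beta_i\|\to\infty$. After recentering and passing to a subsequence, $\beta_i/\|\beta_i\|$ converges to a nonzero balanced current $\lambda$. By \eqref{eq:boxes}, no two geodesics in the support of $\lambda$ cross. Put $o$ on a geodesic $\ell$ in this support. Then $V_\lambda$ vanishes at both ends of $\ell$. Being linear, it is a multiple of $\langle n_\ell,\cdot\rangle$. Being nonnegative on the future null cone, it is zero. Hence $\lambda=0$, a contradiction.

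By the claim, the $\alpha$-masses of the boxes $u^{-1}(B)$, for squares $B$, are uniformly bounded. The box $(-\infty,0)\times(1,2^n)$ contains $n$ disjoint squares, so its mass is at least $nc$. Applying this to $u^{-1}(B)$ and $u^{-1}(B^\perp)$ shows that $u^{-1}$ distorts the cross-ratio of every square by a bounded amount. The Beurling-Ahlfors criterion gives $K'$.
\end{proof}

\begin{lemma}\label{lem:closed}
If a current $\alpha$ of full support is invariant under a torsion-free cocompact group $\Gamma_0\subset G$, then $u_*\alpha$ is balanced for some quasisymmetric $u$.
\end{lemma}

\begin{proof}
The length of $\alpha$ is a continuous proper function on $T(\HH/\Gamma_0)$, by \cite{Bo}. Let $u$ represent a minimum, and put $\beta=u_*\alpha$ and $\Gamma_1=u\Gamma_0u^{-1}$.

The derivative of the length of $\beta$ under the twist along a simple closed geodesic $g$ is $\int_g\cos\vartheta\,d\beta$. Here $\vartheta$ is the angle of intersection, and the integral is over the geodesics crossing one period of $g$. For weighted closed geodesics $\beta$ this is the formula of Kerckhoff and Wolpert \cite{Ke,Wo}. Its integrated form extends to all currents, because weighted closed geodesics are dense and the intersection number with $g$ is continuous \cite{Bo}. At the minimum all these integrals vanish.

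For $g\in\Gamma_1$, the function $V_\beta\circ g^{-1}$ is $V_\beta$ computed from the base point $go$. Hence $V_\beta-V_\beta\circ g^{-1}=\langle\tau(g),\cdot\rangle$ for a cocycle $\tau:\Gamma_1\to\R^{2,1}$, whose cohomology class does not depend on $o$. For generic $o$, $\tau(g)$ is the integral of $n_\gamma$ over the geodesics separating $o$ from $go$. Taking $o$ on the axis of $g$, with unit normal $n_g$, gives
$$
\langle\tau(g),n_g\rangle=\pm\int_g\cos\vartheta\,d\beta.
$$
The group $H^1(\Gamma_1,\R^{2,1})$ is the tangent space to the Teichm\"uller space. The left side above is, up to a constant factor, the derivative of the length of $g$ in the direction $[\tau]$ (cf. \cite{GM}). The differentials of the lengths of simple closed geodesics span the cotangent space, so $[\tau]=0$.

After subtracting a linear function, $V_\beta$ is therefore $\Gamma_1$-invariant. It is homogeneous of degree one, so it then vanishes on the null eigenvectors of all nontrivial elements of $\Gamma_1$. These are dense in the null cone, which proves the lemma.
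\end{proof}

\section{The geodesic current of a network}\label{sec:network}

We attach to a network the jump measure of its boundary energy. This construction goes back to Beurling and Deny \cite{BD} and to Doob \cite{Do}.

\begin{lemma}\label{lem:current}
Each network $N$ has an associated current $\alpha_N$ of full support, which depends continuously on $N$ in a bounded family. If $w$ is quasisymmetric and $w^*N'=N$, then $w_*\alpha_N=\alpha_{N'}$.
\end{lemma}

\begin{proof}
Compactify $G$ by declaring that $x\to\xi\in S^1$ when $x(o)\to\xi$. Quasisymmetric maps act on $G\cup S^1$ by homeomorphisms. Let $\mathcal A$ be the space of real continuous functions $F$ on $G\cup S^1$ with
$$
\int_G\big(\osc_{B(x,1)}F\big)^2\,dx<\infty.
$$
One may use any other radius here, or sum over a net. So $\mathcal A$ is invariant under quasisymmetric maps. It is a lattice. It contains $x\mapsto\Phi(x(o))$ for every Euclidean Lipschitz function $\Phi$ on the closed disk model. Put
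$$
\E(F)=\frac12\iint(F(x)-F(y))^2k(x,y)\,d\mu(x)\,d\mu(y)
$$
and
$$
\Delta F(x)=\int(F(x)-F(y))k(x,y)\,d\mu(y).
$$
For $F\in\mathcal A$, the integrals defining $\E(F)$ and $\|\Delta F\|_{L^2(\mu)}^2$ converge, with tails that are uniformly small over a bounded family.

The operator $\Delta$ is bounded and self-adjoint on $L^2(\mu)$, and $\langle\Delta\phi,\phi\rangle=\E(\phi)$. We claim that its spectrum lies in an interval $[1/C,C]$ that depends only on $M$. For $\phi\in L^2(\mu)$, let $\bar\phi(x)$ be its $\mu$-average over $\overline B(x,1)$. The network conditions give
\begin{gather*}
\iint_{d(x,y)\le1}(\bar\phi(x)-\bar\phi(y))^2\,dx\,dy\le C\E(\phi),\\
\int\phi^2\,d\mu\le C\int\bar\phi^{\,2}\,dx+C\E(\phi).
\end{gather*}
Since $G$ is not amenable, $\int\bar\phi^{\,2}dx$ is at most a constant times the double integral above. The claim follows.

For $F\in\mathcal A$ with boundary values $f$, let $Q(f)$ be the infimum of $\E$ over all extensions of $f$ in $\mathcal A$. This is a quadratic form, and
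\begin{equation}\label{eq:trace}
Q(f)=\min_{\phi\in L^2(\mu)}\E(F+\phi)=\E(F)-\langle\Delta F,\Delta^{-1}\Delta F\rangle.
\end{equation}
Indeed, $C_c(G)\subset\mathcal A$ is dense in $L^2(\mu)$. Conversely, suppose that $\phi\in\mathcal A$ vanishes on $S^1$, and let $\phi_\epsilon$ be its truncation at $\pm\epsilon$. Then $\phi-\phi_\epsilon\in C_c(G)$, and $\E(\phi_\epsilon)\to0$ by dominated convergence.

Since $\E(|F|)\le\E(F)$, we have $Q(|f|)\le Q(f)$. Thus the bilinear form satisfies $Q(f,g)\le0$ for $f,g\ge0$ with disjoint supports. A positive bilinear form of this kind is represented by a measure. We obtain a unique symmetric Radon measure $\alpha_N$ on pairs of distinct points of $S^1$ such that
$$
-Q(f,g)=\int f(a)g(b)\,d\alpha_N(a,b)
$$
whenever the supports are disjoint. We regard $\alpha_N$ as a current. The last assertion of the lemma follows from the invariance of $\mathcal A$.

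To prove that the support is full, suppose that $Q(f,g)=0$ for nonzero $f,g\ge0$ with disjoint supports. Let $F$ extend $f-g$, and let $U=F+\phi$ be the minimizer in \eqref{eq:trace}. Then $|U|-|F|\in L^2(\mu)$ and
$$
\E(|U|)\le\E(U)=Q(f-g)=Q(f+g).
$$
So $|U|$ is a minimizer for $f+g$, and $\Delta U^+=\Delta U^-=0$ almost everywhere. Neither $U^+$ nor $U^-$ is zero, because $U^\pm-F^\pm\in L^2(\mu)$ while $F^\pm\notin L^2(\mu)$. A nonnegative solution of $\Delta W=0$ that vanishes on a set of positive measure is zero. In fact, it vanishes almost everywhere within distance $3$ of almost every one of its zeros, and every closed unit ball has positive mass. Hence $U^+$ and $U^-$ are both positive almost everywhere, which is absurd.

Finally, fix $F$ and a bounded family. In \eqref{eq:trace}, replace $\Delta^{-1}$ by a polynomial in $\Delta$, and insert compactly supported continuous cutoffs in $\E(F)$ and $\Delta F$. The error can be made uniformly small. What remains is a finite sum of integrals, against powers of $\mu$, of compactly supported continuous functions built from $k$. This is continuous in $N$. So $Q(f)$, and therefore $\alpha_N$, is continuous in $N$.
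\end{proof}

\noindent{\it Proof of Proposition \ref{prop}.}
Every bounded family lies in a compact $G$-invariant bounded family. By Lemma \ref{lem:current}, its currents lie in a compact $G$-invariant set of currents of full support. In particular, each $\alpha_N$ is uniform. We define $u_N$ to be the normalized quasisymmetric map for which $(u_N)_*\alpha_N$ is balanced. By Lemma \ref{lem:unique}, there is at most one such map.

For existence, we approximate $N=(k,\mu)$ by periodic networks. Let $B_n=B(1,n)\subset G$. By residual finiteness, there is a torsion-free cocompact group $\Gamma_n$ whose translates of $B_n$ are at mutual distance greater than $M$. Let $\mu_n$ be the sum of the translates of $\mu|_{B_n}$ and of the Haar measure on $G\setminus\Gamma_nB_{n-3}$.

Fix a $G$-invariant kernel $k_0$ satisfying the network conditions with the constant $M$. Take a $1$-Lipschitz function $0\le\chi\le1$ that equals $1$ on $B_{n-2}$ and vanishes outside $B_{n-1}$. On $B_n\times B_n$ put
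$$
k_n(x,y)=k_0(x,y)+\chi(x)\chi(y)\big(k(x,y)-k_0(x,y)\big).
$$
Extend $k_n$ by $\Gamma_n$-invariance, and by $k_0$ elsewhere. The $\Gamma_n$-invariant networks $N_n=(k_n,\mu_n)$ form a bounded family and converge to $N$.

The maps $u_{N_n}$ exist by Lemma \ref{lem:closed}, and they are uniformly quasisymmetric by Lemma \ref{lem:bound}. Let $u$ be a subsequential limit. The balanced currents $(u_{N_n})_*\alpha_{N_n}$ have bounded norms and converge to $u_*\alpha_N$ along this subsequence. So $u_*\alpha_N$ is balanced, and $u_N=u$ exists.

Property (i) follows from Lemma \ref{lem:current} and uniqueness. The uniform bound in (ii) is Lemma \ref{lem:bound}. The limiting argument just given applies to any convergent sequence in a bounded family, and together with uniqueness it proves continuity. {\it End of proof of Proposition \ref{prop}.}

\end{document}
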